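\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bu}{\mathbf u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\rW}{\mathrm W}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
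\newcommand{\Ptr}{\Pi_{\mathrm{tr}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Smoothness and analyticity of cylindrical singular sets]{Smoothness and analyticity of cylindrical singular sets of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the whole $k$-cylindrical singular set of a mean curvature flow in $\R^{n+1}$ is locally contained in a $k$-dimensional $C^\infty$-submanifold, and that its set of times has Hausdorff dimension zero. After removing an open and closed part of locally finite $(k-1)$-dimensional measure, it is itself a real analytic $k$-dimensional submanifold. This improves the $C^{2,\alpha}$ theorem of Sun, Wang and Xue. As a consequence, the singular set of a closed mean convex flow in $\R^3$ consists of finitely many points and finitely many closed analytic curves, and closed mean convex flows of any dimension are smooth at almost every time.
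\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A thin torus of revolution moving by mean curvature collapses to a circle, so cylindrical singularities need not be isolated. Sun, Wang and Xue \cite{SWX} proved that, outside a subset of lower dimension, they lie locally in a $C^{2,\alpha}$-submanifold. We show that all of them lie locally in a $C^\infty$-submanifold, and that outside a subset of lower dimension they \emph{form} a real analytic submanifold.

We use the setting of \cite{SWX}. A \textbf{mean curvature flow} is a unit-regular integral Brakke flow $t\mapsto\bM(t)$ of dimension $n\ge2$ in $\R^{n+1}$, with finite entropy, on an open time interval. The rescaled mean curvature flow (RMCF) based at $p=(X,t)$ is
\[
\cM^p(\tau)=e^{\tau/2}\big(\bM(t-e^{-\tau})-X\big).
\]
For $1\le k\le n-1$ put $m=n-k$, $\varrho=\sqrt{2m}$ and $\cC_{n,k}=S^m(\varrho)\times\R^k$. Let $\cS_k(\bM)$ be the set of \textbf{$k$-cylindrical singularities}: the points $p$ for which $\cM^p(\tau)$ converges locally smoothly, with multiplicity one, to a rotation $\cC_p$ of $\cC_{n,k}$. By the normal form theorem of Sun and Xue (\cite{SX1}, see also \cite[Theorem 6.1]{SWX}), after a rotation $\cM^p(\tau)$ is the graph over $\cC_{n,k}$ of
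\begin{equation}\label{eq:normalform}
\frac{\varrho}{4\tau}\sum_{i\in\mathcal I}(y_i^2-2)+o(\tau^{-1})\quad\text{in }C^1_{\rm loc},
\end{equation}
for some $\mathcal I\subset\{1,\dots,k\}$. We call $\rk(p)=|\mathcal I|$ the \textbf{rank} of $p$. The points of rank zero form the degenerate set $\cS_k(\bM)_+$ of \cite{SWX}. Let $\ft$ be the time function on spacetime.

\begin{theorem}\label{thm:main}
Let $\bM$ be a mean curvature flow in $\R^{n+1}$ and let $1\le k\le n-1$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item Every $p\in\cS_k(\bM)$ has a spacetime neighborhood in which $\cS_k(\bM)$ is contained in a properly embedded $C^\infty$-submanifold of dimension $k-\rk(p)$.
\item $\dim_H\ft(\cS_k(\bM))=0$.
\item $\cS_k(\bM)$ is the disjoint union of two relatively open sets $\cS_k^{\rm an}$ and $\cS_k^{\rm low}$ with the following properties.
\begin{itemize}
\item $\cS_k^{\rm an}$ is a $k$-dimensional real analytic submanifold on which $\ft$ is locally constant. A neighborhood of it contains no other singularity of $\bM$.
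\item Near each of its points, $\cS_k^{\rm low}$ has finite $(k-1)$-dimensional parabolic Hausdorff measure and is covered by finitely many $(k-1)$-dimensional $C^\infty$-submanifolds. In particular $\cS_1^{\rm low}$ is discrete.
\end{itemize}
\end{enumerate}
\end{theorem}

For comparison, \cite[Theorem 1.1]{SWX} places only $\cS_k(\bM)_+$ in $k$-dimensional submanifolds, of class $C^{2,\alpha}$ with $\alpha<\min\{1,2/m\}$. It bounds $\dim_H\ft(\cS_k(\bM)_+)$ by $k/(3+\min\{1,2/m\})$, and it bounds the parabolic dimension of the rest of $\cS_k(\bM)$ by $k-1$.

In the next two statements $\bM$ starts from a closed smooth embedded hypersurface and is cyclic mod $2$, as are the flows obtained by elliptic regularization. Spherical singularities are understood to have multiplicity one.

\begin{corollary}\label{cor:times}
If every singularity of $\bM$ is spherical or cylindrical, then the set of singular times has Hausdorff dimension zero. In particular $\bM$ is smooth at almost every time, and each connected component of the singular set lies in one time slice.
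\end{corollary}

\begin{corollary}\label{cor:white}
If every singularity of $\bM$ is spherical or $1$-cylindrical, then the singular set consists of finitely many points and finitely many disjoint closed embedded real analytic curves, each in one time slice. In particular there are only finitely many singular times.
\end{corollary}

Corollary \ref{cor:times} applies to all mean convex flows \cite{W03,W15}. Corollary \ref{cor:white} applies to mean convex surfaces in $\R^3$, to $2$-convex hypersurfaces, and, by \cite{Bre,BK}, to surfaces of genus zero. For these flows it proves White's conjecture that the singular set consists of isolated points and curves \cite[\S5]{W02}, and the conjecture of Colding and Minicozzi that it has finitely many components \cite{CM16}. Theorem \ref{thm:main}(iii) also answers two conjectures recorded in \cite{SX2} in the negative for flows in $\R^3$. A smooth curve that is not analytic cannot be the singular set of a mean convex flow, and nondegenerate neckpinches cannot accumulate at a degenerate one (a ``firecracker'').

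For $k\ge2$ we do not prove that there are finitely many singular times, or that the submanifolds in (i) can be chosen analytic along $\cS_k^{\rm low}$.

\subsection{Earlier work on singular sets}
White \cite{W97} bounded the parabolic dimension of $\cS_k(\bM)$ by $k$. Colding and Minicozzi \cite{CM16} used their uniqueness theorem for cylindrical tangent flows \cite{CM15} to place it in Lipschitz submanifolds. They deduced the last sentence of Corollary \ref{cor:times} when only cylinders with $k\le2$ occur. To our knowledge, \cite{SWX} is the best earlier regularity result. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} recently showed that the singular set is finite for generic surfaces and for generic mean convex hypersurfaces. Zeng \cite{Z} obtained finitely many components under two topological hypotheses on the singular set.

Two constructions show the limits of (iii). Tsiamis \cite{T} realizes any closed subset of $\R^k$ as a singular set after an arbitrarily small smooth perturbation of the ambient metric, so (iii) has to use the analyticity of the metric. Huang and Zhao \cite{HZ} construct incomplete flows that converge to a cylinder faster than any exponential without being cylinders. Thus a local unique continuation argument such as ours can describe the singular set, but cannot determine the flow.

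In related problems, Zaag \cite{Zaag} proved $C^2$ regularity of certain blow-up sets of semilinear heat equations, and Franceschini and Zato\'n \cite{FZ} proved $C^\infty$ regularity of the singular set in the obstacle problem outside a subset of lower dimension.

\subsection{Sketch of the proof}
As in \cite{SWX}, we use Whitney's extension theorem. We do not, however, take the Whitney data from an asymptotic expansion of the flow. We regard the graphical function of $\cM^q$ as a function of the base point $q$. Its derivatives in $q$ solve linearized equations and may grow exponentially. Order by order, there is exactly one way to correct their initial values by unstable eigenfunctions so that they grow subexponentially. These corrections are the Taylor coefficients of a smooth map $G$ that vanishes on $\cS_k(\bM)$. Parts (i) and (ii) then follow from the implicit function theorem and Sard's theorem. The construction adapts the Lyapunov--Perron method on a scale of weighted spaces, cf.\ \cite{VvG}. It needs a graphical radius much larger than $\sqrt\tau$, uniformly in the singular point.

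For (iii), restrict $G$ to a smooth $k$-manifold that contains $\cS_k(\bM)$ near $p$. If it vanishes to finite order at $p$, its zero set has codimension at least one. Otherwise all derivatives of the normalized flow along the axis, \emph{in the unrescaled variable}, stay bounded at $p$. We then show that the flow remains a holomorphic, nearly round tube over a fixed complex neighborhood up to the singular time. Each time step could amplify the unstable mode. The Schwarz lemma cancels this growth, at the cost of a small part of the neighborhood, provided that a long jet at $p$ is under control. We lengthen the controlled jet by the factor $3/2$ in each step, which makes the losses summable.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes coordinates and notation. Section \ref{sec:radius} proves the radius estimate, Section \ref{sec:G} constructs $G$, and Section \ref{sec:analytic} treats points of infinite order. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}. Appendix \ref{app} contains two short time results.

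\section{Preliminary}\label{sec:prelim}

\subsection{Uniform convergence to cylinders}
A time slice is $\delta$-close to a cylinder if in $B_{1/\delta}$ it is a graph over that cylinder with $C^{\lfloor1/\delta\rfloor}$ norm at most $\delta$.

\begin{theorem}[\cite{CM15}; in this form {\cite[\S1.3]{BL1}}]\label{thm:stability}
For every $\eps>0$ there is $\delta>0$ such that, if a RMCF is $\delta$-close to rotations of $\cC_{n,k}$ at two times, then it is $\eps$-close to one fixed rotation of $\cC_{n,k}$ on the whole interval between them.
\end{theorem}

We write $q=(x_q,y_q,t_q)\in\R^{m+1}\times\R^k\times\R$. Throughout, $p_\circ=(0,0,0)\in\cS_k(\bM)$ has tangent flow $\cC_{n,k}$, and $K$ is the intersection of $\cS_k(\bM)$ with a small closed ball about $p_\circ$. It has the following properties, see \cite{CM16} and \cite[\S6.3]{SWX}.
\begin{enumerate}[label=(K\arabic*)]
\item $K$ is compact.
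\item $\cM^p(\tau)\to\cC_p$ uniformly in $p\in K$. The axis of $\cC_p$ is a graph $\{x=b_py\}$, where the matrix $b_p$ is continuous in $p$ and $b_{p_\circ}=0$.
\item If $p\in K$ and $q$ is any singularity in that ball, then $|x_q-x_p|+|t_q-t_p|^{1/2}\le\frac12|y_q-y_p|$.
\end{enumerate}
Indeed, (K2) follows from Theorem \ref{thm:stability} and (K1). For (K3), blow up at the parabolic distance from $p$ to $q$: by (K2) the limit is a shrinking cylinder, and limits of singular points are singular.

\subsection{Tubes and their support functions}
Let $\omega$ range over the unit sphere $S^m$. We write $\nabla$ for derivatives on $S^m$, and $D$ or subscripts for derivatives on $\R^k$. A function $h$ on $S^m\times B$, where $B\subset\R^k$ is a ball, with $A:=\nabla^2h+hI>0$ defines the \textbf{tube}
\[
X(\omega,y)=(h\omega+\nabla h,\ y).
\]
Its cross sections are convex, with support functions $h(\cdot,y)$. The vector $\mathbf n=(\omega,-Dh)$ is an outer normal. The tangent space is the orthogonal sum of the vectors $dX(e)=(Ae,0)$, $e\in T_\omega S^m$, and the span of the vectors $dX(\partial_i-A^{-1}\nabla h_i)=(h_i\omega,e_i)$, whose Gram matrix is $g_{ij}=\delta_{ij}+h_ih_j$. On these two spaces $d\mathbf n\cdot dX$ equals $A$ and $\langle A^{-1}\nabla h_i,\nabla h_j\rangle-h_{ij}$, respectively. Since $\partial_tX\cdot\mathbf n=\partial_th$, mean curvature flow of tubes is
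\begin{equation}\label{eq:mcf}
\partial_th=\bH[h]:=-\tr A^{-1}+g^{ij}\big(h_{ij}-\langle A^{-1}\nabla h_i,\nabla h_j\rangle\big).
\end{equation}
This is parabolic whenever $A>0$: the symbol of the linearization at $(\xi,\zeta)$ is $|A^{-1}\xi|^2+g^{ij}\hat\zeta_i\hat\zeta_j$, where $\hat\zeta_i=\zeta_i-\langle A^{-1}\xi,\nabla h_i\rangle$.

Let $r=e^{-\tau/2}$. For a RMCF we call the axial variable $z$ and write the support function as $\varrho+u(\omega,z,\tau)$. Then
\begin{equation}\label{eq:rmcf}
\partial_\tau u=\cF(u):=\bH[\varrho+u]+\tfrac12(\varrho+u)-\tfrac12z\cdot Du=Lu+Q(u),
\end{equation}
where $L=\frac1{2m}\Delta_\omega+\Delta_z-\frac12z\cdot D+1$, and $Q$ vanishes to second order, with quadratic part
\begin{equation}\label{eq:Q2}
Q_2(u)=-\varrho^{-3}|\nabla^2u+uI|^2-\varrho^{-1}|\nabla Du|^2.
\end{equation}
The rotation of $\cC_{n,k}$ with axis $\{x=bz\}$ is the stationary solution
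\[
u_b=\omega\cdot bz+E(b),\qquad E(b)=\varrho\Big(\big(1+\textstyle\sum_i(\omega\cdot be_i)^2\big)^{1/2}-1\Big).
\]

\subsection{The $L$-operator}
The space $L^2$ carries the weight $e^{-|z|^2/4}$. The spectrum of $-L$ is discrete, see \cite[\S2.3]{SWX}. Its negative eigenvalues are $-1$ and $-\frac12$, with eigenfunctions $1$ and $\omega_i,z_j$. We call their span $\rW_-$. The kernel consists of the functions $P_a+\omega\cdot bz$, where $a$ is a symmetric matrix and $P_a=z\cdot az-2\tr a$. Let $\Pi_{<0}$ and $\Pi_{=0}$ be the orthogonal projections onto these two spaces.

By Mehler's formula, the kernel of $e^{sL}$ is the product of $e^s$, a heat kernel on $S^m$, and the Gaussian with mean $e^{-s/2}z$ and covariance $2(1-e^{-s})I$. Hence
\begin{align}
\sup_{|z|\le e^{s/2}}|e^{sL}v|&\le Ce^s\|v\|_{L^2}&&(s\ge1),\label{eq:M1}\\
\sup_{|z|\le R}|e^{sL}v|&\le e^s\Big(\sup_{|z|\le2R}|v|+Ce^{-R^2/8}\sup\frac{|v|}{1+|z|^2}\Big)&&(s\ge0).\label{eq:M2}
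\end{align}

\subsection{Necks}
A time slice \textbf{contains} a tube if it is the area measure of the tube in a neighborhood of the solid tube, and the points of the tube are regular points of the flow. Let $\Ptr$ be the projection of $L^2(S^m)$ onto the span of the $\omega_i$. Write the support function as $\varrho+c\cdot\omega+\phi$ with $\Ptr\phi=0$, and call $c:B\to\R^{m+1}$ the \textbf{axis}. The slice is a \textbf{neck} over $B$ if it contains the tube and nothing else in $\{|x-c(y)|<10\sqrt n,\ y\in B\}$. It is an \textbf{$\eps$-neck} if also $\|Dc\|_{C^{1,\alpha}}+\|\phi\|_{C^{2,\alpha}}\le\eps$. From now on $\alpha=\frac12$, and norms over $B$ are norms over $S^m\times B$.

The next lemma is a standard consequence of pseudolocality. We prove it in Appendix \ref{app}.

\begin{lemma}\label{lem:persist}
Given $\eta>0$ and $S\ge1$ there are $\eps>0$ and $R_0$ with the following properties.
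\begin{enumerate}[label={\normalfont(\alph*)}]
\item If $\bM(-1)$ is an $\eps$-neck over $B_R$ with axis $c$, then for $-1\le t\le-e^{-S}$ the flow in $\{|x-c(y)|<7\sqrt n,\ |y|<R-R_0\}$ is a smooth family of tubes, and $h-c\cdot\omega-\varrho\sqrt{-t}$ has parabolic $C^{2,\alpha}$ norm at most $\eta$.
\item If a slice $\cM(\tau)$ of a RMCF is an $\eps$-neck over $B_R$ with $R\ge10R_0$, then for $1\le s\le S$ the slice $\cM(\tau+s)$ is a neck over $B'=B_{e^{s/2}R/2}$, and
\[
\|u(\tau+s)\|_{C^j(B')}\le C_{j,S}\big(\|u(\tau)\|_{C^0(B_R)}+e^{-R/(4k)}\big).
\]
\end{enumerate}
\end{lemma}

Since $7e^{1/2}>11$, the necks produced by this lemma remain necks after a small rotation or dilation.

\subsection{Use of constants}
Constants may depend on $n$ and on the entropy of $\bM$, and from Section \ref{sec:G} on also on $\bM$ and $K$, unless we say otherwise. They never depend on the point of $K$ under consideration.

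\section{A uniform estimate of the graphical radius}\label{sec:radius}

\begin{proposition}\label{prop:radius}
If $K$ is small enough, then for all large $\tau$ and all $p\in K$ the slice $\cM^p(\tau)$ contains a tube over $B_{4\tau^{3/5}}$ whose support function $\varrho+u^p$ satisfies
\begin{equation}\label{eq:bounds}
A\ge\varrho/2,\qquad|Du^p|+|\nabla Du^p|+|D^2u^p|\le C,\qquad|\partial^ju^p|\le C_j\tau^{C_j}.
\end{equation}
Here $\partial$ denotes derivatives in $(\omega,z,\tau)$. Moreover $u^p\to u_{b_p}$ locally smoothly, uniformly in $p\in K$.
\end{proposition}

What matters is that $\frac35>\frac12$, and that the estimate is uniform although the rank may jump on $K$. The two ingredients are familiar. One is the Riccati equation for the quadratic mode, as in \cite{SX1,BL1}. The other is a change of base point along the axis, as in \cite{HV} and \cite[\S4]{SWX}.

For small $\delta>0$ let $\ell=(\log\delta)^2$. In this section $X\la Y$ means that $X\le C_\eps\delta^{-\eps}Y$ for every $\eps>0$. A slice is \textbf{$\delta$-round} if it is a neck over $B_\ell$ with $\|u\|_{C^3}\le\delta$. Let $\bP(\delta,T)$ be the statement that for every $p\in K$ and $\tau\ge T$ some rotation of $\cM^p(\tau)$ is $\delta$-round.

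\begin{lemma}\label{lem:riccati}
Let $\delta$ be small, assume $\bP(\delta,T-2\ell)$, let $p\in K$, and rotate the flow so that $\cM^p(T)$ is $\delta$-round. Then for $T\le\tau\le T+\frac12\delta^{-3/2}$ the slice $\cM^p(\tau)$ is a neck over $B_{2\ell}$, and there are $a(\tau),b(\tau)$ with
\begin{equation}\label{eq:profile}
\|u-P_a-\omega\cdot bz\|_{C^3(B_{2\ell})}\la\delta^2,\qquad|a|+|b|\la\delta.
\end{equation}
Every eigenvalue $\lambda$ of $a(\tau)$ satisfies $-\lambda\la\delta^{3/2}$ and $\lambda\la(\tau-T)^{-1}$.
\end{lemma}

\begin{proof}
For each $\tau$ choose a rotation as in $\bP$. Call the angle between the corresponding axis and $\{x=0\}$ the tilt at time $\tau$. By Lemma \ref{lem:persist}(b), a $\delta$-round slice is followed, between $10$ and $20$ time units later, by necks over $B_{10\ell}$ with $\|u\|_{C^j}\le C_j\delta$. So the tilt changes by $O(\delta)$ over a time interval of length at most one.

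Suppose that the tilt is at most $\ell\delta$ on $[T,T']$, where $T\le T'\le T+\delta^{-3/2}$. Then on $[T-\ell,T'+\ell]$ we have necks with $\|u\|_{C^j(B_{5\ell})}\la\delta$ for every $j$. Let $\tilde u=\chi u$, where the cutoff $\chi(z)$ is $1$ on $B_{4\ell}$ and is supported in $B_{5\ell}$. The function $(\partial_\tau-L)\tilde u$ is bounded and equals $Q(u)$ on $B_{4\ell}$, so its $L^2$ norm is $\la\delta^2$. Define $a,b$ by $\Pi_{=0}\tilde u=P_a+\omega\cdot bz$. Integrating the stable modes forward and the unstable modes backward over a time $\ell/2$ gives
\[
\|\tilde u-\Pi_{=0}\tilde u\|_{L^2}+|a'|+|b'|\la\delta^2\quad\text{on }[T-\ell/2,T'].
\]
For $\tau\in[T,T']$ apply Duhamel's formula on $[\tau-s,\tau]$ with $e^{s/2}=2\ell$. By \eqref{eq:M1} and \eqref{eq:M2} we get $|u-\Pi_{=0}\tilde u|\la\delta^2$ on $B_{2\ell}$. Interpolation with the $C^j$ bounds gives \eqref{eq:profile} on $[T,T']$.

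Hence $\Pi_{=0}(\partial_\tau-L)\tilde u$ differs from $\Pi_{=0}Q_2(P_a+\omega\cdot bz)$ by $\la\delta^3$. By \eqref{eq:Q2}, $Q_2(P_a+\omega\cdot bz)$ is $-P_a^2/(2\varrho)$ plus a function of $\omega$ alone. Such functions are orthogonal to $\ker L$, and the product rule for Hermite polynomials gives $\Pi_{=0}(P_a^2)=8P_{a^2}$. Thus
\begin{equation}\label{eq:ode}
|a'+4\varrho^{-1}a^2|+|b'|\la\delta^3\quad\text{on }[T,T'].
\end{equation}
In particular $|b|\le C\delta$ there. The slope of the chosen axis is $b+O(\delta)$, so the tilt is at most $C\delta$ on $[T,T'+1]$. By induction we may take $T'=T+\delta^{-3/2}$.

Let $\lambda$ be the largest or the smallest eigenvalue of $a$. It is Lipschitz in $\tau$. By \eqref{eq:ode} there is $\sigma$ with $2\varrho\delta^{3/2}\le\sigma\la\delta^{3/2}$ such that $\lambda'\le-2\lambda^2/\varrho$ almost everywhere on $\{|\lambda|\ge\sigma\}$. If $\lambda\le-\sigma$ at some time, then $\lambda$ would reach $-\infty$ within time $\frac14\delta^{-3/2}$. This gives the lower bound. The same inequality gives $\lambda\le\max\{\sigma,\varrho/(2(\tau-T))\}$.
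\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:radius}]
\textbf{Step 1 (A uniform rate).} In Lemma \ref{lem:riccati} we have $|a|\la\delta^{1.01}$ at time $T+\delta^{-1.01}$. After the rotation that removes $b$, that slice is $\delta/2$-round. So for small $\delta$, $\bP(\delta,T)$ implies $\bP(\delta/2,T+2\delta^{-1.01})$. Starting from (K2) and iterating, we find that for every large $\tau$ there is $\delta\in[\tau^{-0.99},2\tau^{-0.99}]$ such that $\bP(\delta,\tau/2)$ holds. Fix such $\tau,\delta$ and fix $p\in K$.

\textbf{Step 2 (Change of base point).} Let $R=5\tau^{3/5}$, so that $\delta^{-0.6}\le R\le\delta^{-0.61}$, and let $T=\tau-2\log R$. Translate, rotate and dilate so that $p$ is the origin and the slice $\cM^p(T)$ becomes $\bM(-1)$ and is $\delta$-round. We have to describe $R\,\bM(-R^{-2})$. Let $a,b$ be given by Lemma \ref{lem:riccati} at time $T$. For $|z_0|\le1$ put
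\[
q=(0,z_0,t_0),\qquad t_0=2\varrho^{-1}z_0\cdot az_0\in[-\delta^{1.4},\delta^{0.9}].
\]
Let $\varrho+v(s)$ be the support function of the RMCF based at $q$, with the time $s$ shifted so that $s=0$ corresponds to $t=-1$. Then $\varrho+v(z,0)=(1+t_0)^{-1/2}(\varrho+u(z_0+\sqrt{1+t_0}\,z))$. By \eqref{eq:profile} and the choice of $t_0$,
\[
|v(0)-w|\la\delta^2\ \text{ on }B_\ell,\qquad w:=P_a+2z\cdot az_0+\omega\cdot b(z+z_0).
\]
The polynomial $w$ is orthogonal to the constants, so $|e^{sL}w|\la\delta e^{s/2}$ on $B_\ell$.

We claim that, as long as $e^{s/2}\le\delta^{-0.7}$ and $t\le -R^{-2}$, the slices are necks and
\begin{equation}\label{eq:boot}
|v(s)|\le\delta^{0.99}e^{s/2}\quad\text{on }B_{\ell/8}.
\end{equation}
If this holds on $[0,s_1]$, then on $[0,s_1+5]$ we have necks with $\|v(s)\|_{C^3(B_{\ell/2})}\le C\delta^{0.99}e^{s/2}$. This follows from Lemma \ref{lem:riccati} for $s\le5$ and from Lemma \ref{lem:persist}(b) for $s\ge5$. Cut $v$ off between $B_{\ell/4}$ and $B_{\ell/2}$. Duhamel's formula and \eqref{eq:M2} give, on $B_{\ell/8}$,
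\[
|v(s)|\la\delta e^{s/2}+\delta^2e^s+\int_0^se^{s-s'}\delta^{1.98}e^{s'}\,ds'\la\delta e^{s/2}.
\]
This improves \eqref{eq:boot} and proves the claim.

\textbf{Step 3 (Conclusion).} The time $t=-R^{-2}$ corresponds to $(1+t_0)e^{-s}=t_0+R^{-2}\in[0.99R^{-2},2\delta^{0.9}]$. This $s$ is large and lies in the range of the claim. So near $(0,Rz_0)$, at the scale $(1+R^2t_0)^{1/2}\in[0.99,\tau]$, the slice $R\,\bM(-R^{-2})$ is a neck with $\|v\|_{C^j}\le C_j\delta^{1/4}$. Each of these necks is the innermost sheet around the plane $\{x=0\}$, so together they form one tube over $B_R$. By (K2), the rotation made in Step 2 can be taken as close to the identity as we wish. Undoing it gives a tube over $B_{4\tau^{3/5}}$ that satisfies \eqref{eq:bounds}; time derivatives are bounded by using \eqref{eq:rmcf}. The last assertion is (K2).
\end{proof}

\section{A smooth defining map}\label{sec:G}

Let $p\in K$, and let $h$ be the support function of the tubes of Proposition \ref{prop:radius} in the unrescaled flow. For any spacetime point $q$ with $|q-p|\le e^{-2\tau}$ in the Euclidean distance, define $u^q$ on $B_{3\tau^{3/5}}$ by
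\begin{equation}\label{eq:uq}
\varrho+u^q(\omega,z,\tau)=r^{-1}\big(h(\omega,y_q+rz,t_q-r^2)-x_q\cdot\omega\big).
\end{equation}
This solves \eqref{eq:rmcf}. For $q\in K$ it agrees with the earlier definition, since both describe the component of $\cM^q(\tau)$ over that ball which contains the central neck. Each derivative of $u^q$ in $(q,\omega,z,\tau)$ is bounded by $Ce^{C\tau}$, where $C$ depends on the order. In the direction $\xi=(\xi_x,\xi_y,\xi_t)$,
\begin{equation}\label{eq:jacobi}
\partial_\xi u^q=r^{-1}(Du^q\cdot\xi_y-\xi_x\cdot\omega)+r^{-2}\,\bH[\varrho+u^q]\,\xi_t.
\end{equation}

\begin{proposition}\label{prop:G}
If $K$ is small enough, there is a $C^\infty$ map $G:\R^{n+2}\to\rW_-$ that vanishes on $K$ and has the following property. Let $\gamma$ be a smooth map from a neighborhood of $0\in\R^l$ to $\R^{n+2}$ with $\gamma(0)\in K$. If all derivatives of $G\circ\gamma$ of order at most $N$ vanish at $0$, then for $|\beta|\le N$ and all $j,R,\eps>0$,
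\begin{equation}\label{eq:subexp}
\big\|\partial_y^\beta|_{y=0}\,u^{\gamma(y)}(\tau)\big\|_{C^j(B_R)}=O(e^{\eps\tau})\quad\text{as }\tau\to\infty.
\end{equation}
\end{proposition}

\subsection{The linearized equation}
Let $\tau_0$ be large and put
\[
\tilde u^q=\chi_0(\tau-\tau_0)\,\chi_1(\tau^{-3/5}z)\,u^q.
\]
Here the cutoff $\chi_0$ vanishes near $0$ and is $1$ on $[1,\infty)$, and the cutoff $\chi_1$ is $1$ on $B_1$ and is supported in $B_2$. Since $|u^p|+|\nabla u^p|\le C(1+|z|)$, the bounds \eqref{eq:bounds} hold on all of $S^m\times\R^k$ for the functions $\tilde u^p$, $p\in K$, and for their convex combinations. For $p,q\in K$ define the elliptic operator
\[
L^{p,q}=\int_0^1\cF'\big((1-s)\tilde u^p+s\tilde u^q\big)\,ds.
\]
On functions of $z$ alone, $L^{p,q}+\frac12z\cdot D$ has bounded coefficients, and its second order coefficient is an average of matrices $(g^{ij})\le I$. Hence
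\begin{equation}\label{eq:barrier}
L^{p,q}e^{\eps|z|^2}\le\big(C_0-\tfrac\eps2|z|^2\big)e^{\eps|z|^2}\qquad(0<\eps\le\tfrac19).
\end{equation}
For $0<\eps\le\frac1{10}$ and $\tau_0<T\le\infty$ put
\[
\|v\|_{\eps,T}=\sup_{\tau_0\le\tau\le T}\ \sup_{\omega,z}\ e^{-\eps(\tau+|z|^2)}|v|.
\]
By \eqref{eq:barrier}, the function $e^{C_0\tau+|z|^2/9}$ is a supersolution. So on bounded time intervals the maximum principle holds in the class $\|v\|_{\eps,T}<\infty$. By \eqref{eq:barrier} and exhaustion, the Cauchy problem with smooth data is uniquely solvable in this class.

\begin{lemma}\label{lem:apriori}
One can choose $\tau_0$ and $K$ so that for every $\eps\in(0,\frac1{10}]$ there are $d_\eps,C_\eps>0$ with the following property. Let $p,q\in K$ with $|p-q|\le d_\eps$, let $\tau_0+1\le T<\infty$, and let $v$ be smooth with $\|v\|_{\eps,T}<\infty$ and $v(\tau_0)\in\rW_-$. Then
\[
\|v\|_{\eps,T}\le C_\eps\big(\|(\partial_\tau-L^{p,q})v\|_{\eps,T}+e^{-\eps T}\|\Pi_{<0}v(T)\|_{L^2}\big).
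\]
\end{lemma}

\begin{proof}
We argue twice by contradiction. Take a sequence with $\|v_i\|_{\eps,T_i}=1$ for which the bracket tends to zero. By \eqref{eq:barrier}, $w=e^{\eps(\tau+|z|^2)}$ satisfies $(\partial_\tau-L^{p,q})w\ge w$ outside a ball $B_{R_\eps}$. By the maximum principle, and since an element of $\rW_-$ is controlled by its values on that ball, there are times $\tau_i$ with $\sup_{B_{R_\eps}}|v_i(\tau_i)|\ge ce^{\eps\tau_i}$, where $c>0$ is fixed. By local $W^{2,1}_p$ estimates, a subsequence of $e^{-\eps\tau_i}v_i(\tau_i+\cdot)$ converges locally uniformly to a nonzero solution of $\partial_\tau v=L_\infty v$ on a closed interval $I$, with $|v|\le w$. At a finite left endpoint of $I$ we have $v\in\rW_-$. At a finite right endpoint we have $\Pi_{<0}v=0$. Since $2\eps<\frac14$, we also have $\|v(\tau)\|_{L^2}\le Ce^{\eps\tau}$.

First let $\eps=\frac1{10}$, and suppose that along the sequence $\tau_0\to\infty$ and $p_i,q_i\to p_\circ$. Then $L_\infty=L$. The component of $v$ orthogonal to $\rW_-$ has nonincreasing norm. This norm is zero at the left endpoint, or tends to zero as $\tau\to-\infty$, so the component vanishes. The component in $\rW_-$ is zero at the right endpoint if there is one, and otherwise it is zero because it would grow at least like $e^{\tau/2}$. This contradiction lets us fix $\tau_0$ and $K$ so that the estimate holds for $\eps=\frac1{10}$ and all $p,q\in K$.

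Now let $\eps<\frac1{10}$, and suppose that $p_i$ and $q_i$ converge to the same point $p\in K$. The first case gives $\|v_i\|_{1/10,T_i}\to0$, so $\tau_i\to\infty$. Thus $I$ is unbounded below and $L_\infty=\cF'(u_{b_p})$. The normal variation $v/|\mathbf n|$ then solves the parabolic Jacobi equation of $\cC_p$, and its Gaussian $L^2$ norm on $\cC_p$ is $O(e^{\eps\tau})$ because $|X|\ge|z|$. As before, it takes values in the unstable space of $\cC_p$, which is spanned by $1$ and the coordinates of $X$, and $I\ne\R$. The corresponding space of functions $v$ depends continuously on $b_p$ and equals $\rW_-$ for $b_p=0$. So $\Pi_{<0}$ is injective on it if $K$ is small, independently of $\eps$. Therefore $v$ vanishes at the right endpoint, and hence identically. This is a contradiction.
\end{proof}

Let $\cE$ be the Fr\'echet space of smooth functions on $S^m\times\R^k\times[\tau_0,\infty)$ with $\|\partial^jv\|_{\eps,\infty}<\infty$ for all $j$ and $\eps$. It is an algebra, because $\eps$ is arbitrary. Let $\cE_-=\{v\in\cE:v(\tau_0)\in\rW_-\}$.

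\begin{corollary}\label{cor:inverse}
The maps $\partial_\tau-L^{p,p}:\cE_-\to\cE$, $p\in K$, are isomorphisms, and their inverses are equicontinuous. Moreover each seminorm of $v\in\cE_-$ is bounded by a continuous seminorm of $(\partial_\tau-L^{p,q})v$, uniformly for $|p-q|$ small depending on the seminorm.
\end{corollary}

\begin{proof}
For $v\in\cE_-$ let $T\to\infty$ in Lemma \ref{lem:apriori}. The last term tends to zero, which gives the estimate for $\|v\|_{\eps,\infty}$. The coefficients of $L^{p,q}$, their derivatives, and the inverse of the ellipticity constant grow at most polynomially in $\tau+|z|$. By scaling, so do the constants in the local Schauder estimates. Halving $\eps$ absorbs them, which gives the estimates for derivatives.

For surjectivity, let $g\in\cE$ and solve $(\partial_\tau-L^{p,p})v=g$ with initial value in $\rW_-$. The affine map $v(\tau_0)\mapsto\Pi_{<0}v(T)$ of $\rW_-$ is injective by Lemma \ref{lem:apriori}, so it takes the value zero. The corresponding solutions are bounded in every $\|\cdot\|_{\eps,T}$ independently of $T$. A subsequence converges as $T\to\infty$ to a solution in $\cE_-$.
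\end{proof}

\subsection{Whitney data of infinite order}
\begin{proof}[Proof of Proposition \ref{prop:G}]
Consider formal power series $F(\xi)=\sum F_\beta\xi^\beta$ in $\xi\in\R^{n+2}$, with coefficients in $\cE$, that depend on a pair $p\ne q$ in $K$. Put $d=|p-q|$. We write $F=\cO(j)$ if for each $\beta$ the family $d^{-\max\{j-|\beta|,0\}}F_\beta$ is bounded in $\cE$. Then $\cO(i)\cO(j)=\cO(i+j)$. Truncation at degree $N$ is denoted by $F_{\le N}$.

\textbf{Step 1 (The cutoff error).} Let $\Phi(v)=\partial_\tau v-\cF(v)$ and $f^q=\Phi(\tilde u^q)$. For $p\in K$ let $f^p(\xi)$ be the Taylor series of $q\mapsto f^q$ at $p$, taken pointwise. All these functions are supported in $\{\tau\le\tau_0+1\}\cup\{|z|\ge\tau^{3/5}\}$. On this set
\begin{equation}\label{eq:far}
e^{C\tau}\le C'e^{\eps|z|^2}\qquad\text{for all }C,\eps>0,\text{ with }C'=C'(C,\eps).
\end{equation}
So each coefficient of $f^p(\xi)$ is bounded in $\cE$, and
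\begin{equation}\label{eq:fWhitney}
f^q(\xi)-f^p_{\le N}(q-p+\xi)=\cO(N+1).
\end{equation}
Indeed, for $|\beta|\le N$ the coefficient of $\xi^\beta$ and each of its derivatives are bounded by $Ce^{C\tau}d^{N+1-|\beta|}$. This follows from Taylor's theorem when $d\le e^{-2\tau}$, and from $1\le de^{2\tau}$ otherwise. Now use \eqref{eq:far}.

\textbf{Step 2 (The data).} For $p\in K$ define $V^p(\xi)=\tilde u^p+\sum_{\beta\ne0}V^p_\beta\xi^\beta$, with $V^p_\beta\in\cE_-$, by the formal identity
\begin{equation}\label{eq:V}
\Phi(V^p(\xi))=f^p(\xi).
\end{equation}
The coefficient of $\xi^\beta$ expresses $(\partial_\tau-L^{p,p})V^p_\beta$ in terms of $f^p_\beta$ and coefficients of lower degree. By \eqref{eq:bounds}, the multilinear maps $\Phi^{(j)}(v)$ on $\cE$ are equicontinuous for $v$ in the convex hull of the $\tilde u^p$. So by Corollary \ref{cor:inverse} each $V^p_\beta$ exists, is unique, and is bounded in $\cE$.

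\textbf{Step 3 (Compatibility).} We prove by induction on $N$ that
\begin{equation}\label{eq:VWhitney}
V^q(\xi)-V^p_{\le N}(q-p+\xi)=\cO(N+1).
\end{equation}
For $N=0$ we have to bound $d^{-1}(\tilde u^q-\tilde u^p)$ in each seminorm, and we may assume that $d$ is small. We have $(\partial_\tau-L^{p,q})(\tilde u^q-\tilde u^p)=f^q-f^p$, so the bound follows from \eqref{eq:fWhitney} and Corollary \ref{cor:inverse}.

For $N\ge1$ put $Z=V^q(\xi)-\tilde u^p$ and $Z_N=V^p_{\le N}(q-p+\xi)-\tilde u^p$. Both are $\cO(1)$, and $Z-Z_N=\cO(N)$ by induction. Use \eqref{eq:V} at $q$, with Taylor's formula on the segment from $\tilde u^p$ to $\tilde u^q$, and use \eqref{eq:V} at $p$. This gives
\begin{align*}
\sum_{j=0}^N\frac1{j!}\Phi^{(j)}(\tilde u^p)Z^j&=f^q(\xi)+\cO(N+1),\\
\sum_{j=0}^N\frac1{j!}\Phi^{(j)}(\tilde u^p)Z_N^j&=f^p_{\le N}(q-p+\xi)+\cO(N+1).
\end{align*}
The terms with $j\ge2$ agree up to $\cO(N+1)$. By \eqref{eq:fWhitney} we get $(\partial_\tau-L^{p,p})(Z-Z_N)=\cO(N+1)$. The coefficients of $Z-Z_N$ lie in $\cE_-$, so Corollary \ref{cor:inverse} gives \eqref{eq:VWhitney}.

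\textbf{Step 4 (The map $G$).} Evaluated at $\tau_0$, the estimates \eqref{eq:VWhitney} are the hypotheses of the $C^\infty$ Whitney extension theorem \cite{Wh}. So there is a smooth map $G:\R^{n+2}\to\rW_-$ whose Taylor series at each $p\in K$ is $V^p(\xi)|_{\tau=\tau_0}$. In particular $G(p)=\tilde u^p(\tau_0)=0$.

Let $\gamma$ be as in the statement and $p=\gamma(0)$. As formal series in $y$, both $\tilde u^{\gamma(y)}$ and $V^p(\gamma(y)-p)$ solve $\Phi(\cdot)=f^{\gamma(y)}$. Their values at $\tau_0$ are $0$ and $G(\gamma(y))$, which agree up to degree $N$. By uniqueness for the Cauchy problem and induction on the degree, the two series agree up to degree $N$. The coefficients of the second lie in $\cE$, which gives \eqref{eq:subexp}.
\end{proof}

\begin{corollary}\label{cor:kernel}
If $p\in K$ and $\xi\in\ker dG(p)$, then $\xi_t=0$ and $\xi_x=b_p\xi_y$. If $p=p_\circ$, then also $(\xi_y)_i=0$ for $i\in\mathcal I$, in the coordinates of \eqref{eq:normalform}.
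\end{corollary}

\begin{proof}
By Proposition \ref{prop:G}, the right side of \eqref{eq:jacobi} is locally $O(e^{\tau/4})$ at $q=p$. At $z=0$ we have $\bH[\varrho+u^p]\to-\frac12(\varrho+E(b_p))<0$, so $\xi_t=0$. Then $Du^p\cdot\xi_y-\xi_x\cdot\omega=O(e^{-\tau/4})$, and the limit $\tau\to\infty$ gives $\xi_x=b_p\xi_y$. At $p_\circ$, the same estimate says that the normal component of $(0,\xi_y)$ on $\cM^{p_\circ}(\tau)$ decays exponentially. By \eqref{eq:normalform} this component is $-\frac{\varrho}{2\tau}\sum_{i\in\mathcal I}y_i(\xi_y)_i+o(\tau^{-1})$.
\end{proof}

\section{Analyticity at points of infinite order}\label{sec:analytic}

In this section $\cM=\cM^{p_\circ}$, and we work under the hypothesis of the following proposition.

\begin{proposition}\label{prop:analytic}
Suppose that $G\circ\gamma$ vanishes to infinite order at $y=0$ for some smooth graph $\gamma(y)=(\bar x(y),y,\bar t(y))$ through $p_\circ$. Then near $p_\circ$ the singular set of $\bM$ is a graph $\{(c_\infty(y),y,0)\}$, where $c_\infty$ is real analytic near $0\in\R^k$, and all its points are $k$-cylindrical.
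\end{proposition}

\subsection{The equation in the unrescaled axial variable}
Write the support function as
\[
h(\omega,y,-r^2)=c(y,\tau)\cdot\omega+r(\varrho+\phi),\qquad\Ptr\phi=0,
\]
and put $b=D_yc$, $\psi=\phi-E(b)$ and $U=(b,\psi)$. Since $E(b)$ is even in $\omega$, we have $\Ptr\psi=0$. We regard $U$ as a function of $(y,\tau)$ with values in the complex Banach space of such pairs, with norm $|b|+\|\psi\|_{C^{2,\alpha}(S^m)}$. Equation \eqref{eq:mcf} becomes
\[
r^{-1}\partial_\tau c\cdot\omega+\partial_\tau\phi=\cV:=\tfrac12(\varrho+\phi)+r\bH[h].
\]
Here $A=r(\nabla^2\phi+(\varrho+\phi)I)$ and $Dh=\omega\cdot b+rD\phi$. So $\cV$ is a fixed holomorphic function of $(U,rDU,r^2D^2U)$ near zero, with values in $C^\alpha(S^m)$. It vanishes at $((b,0),0,0)$, because rotated shrinking cylinders are solutions. Its derivative in $\psi$ at zero is $L_0=\frac1{2m}\Delta_\omega+1$. From $\omega\cdot\partial_\tau b=rD\,\Ptr\cV$ and $\partial_\tau\psi=(1-\Ptr)\cV-E'(b)\partial_\tau b$ we obtain
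\begin{equation}\label{eq:U}
\partial_\tau U=\big(0,\ L_0\psi+\cB(U)\psi\big)+\cR(U,rDU,r^2D^2U,r^3D^3U).
\end{equation}
The maps $\cB$ and $\cR$ are holomorphic near zero, depend only on $n$ and $k$, and satisfy
\[
\cB(0)=0,\qquad\cR(U,0,0,0)=0.
\]
We always measure the $\psi$-components of the right side of \eqref{eq:U} in $C^\alpha(S^m)$.

On $\ker\Ptr$, the operator $L_0$ has the eigenvalue $1$ on constants, and its other eigenvalues are at most $-1/m$. Put $\mu=1/(4m)$, and let $\nu\in\{-\mu\}\cup\{\frac14,\frac34,\frac54,\dots\}$. If $\partial_\tau\psi=L_0\psi+g$ on $[T,\infty)$ and $\psi=o(e^\tau)$, then
\begin{equation}\label{eq:maxreg}
\sup_{\tau\ge T}e^{-\nu(\tau-T)}\|\psi\|_{C^{2,\alpha}}\le C(n)\Big(\|\psi(T)\|_{C^{2,\alpha}}+\sup_{\tau\ge T}e^{-\nu(\tau-T)}\|g\|_{C^\alpha}\Big).
\end{equation}
For the part of mean zero this is the Schauder estimate with data bounded in time \cite[Chapters 4 and 5]{Lun}. The mean is integrated forward from $T$ if $\nu>1$, and backward from $\infty$ if $\nu<1$. Thus $\psi=\mathcal K_\nu(\psi(T),g)$, where $\mathcal K_\nu$ is a linear operator that satisfies \eqref{eq:maxreg} for \emph{arbitrary} data, and $\mathcal K_{-\mu}$ is a restriction of $\mathcal K_{1/4}$.

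\begin{lemma}\label{lem:jets}
As $\tau\to\infty$ we have $U(0,\tau)\to0$, and for every $\beta$,
\[
D^\beta b(0,\tau)=O(1),\qquad\|D^\beta\psi(0,\tau)\|_{C^{2,\alpha}}=O(e^{-\mu\tau}).
\]
\end{lemma}

\begin{proof}
The first claim holds because $u^{p_\circ}\to0$. Let $w=u^{\gamma(y)}$. Its Taylor coefficients at $y=0$ satisfy \eqref{eq:subexp}. By \eqref{eq:jacobi},
\[
\bH[\varrho+w]\,\partial_i\bar t=r^2\partial_{y_i}w-r(\partial_{z_i}w-\partial_i\bar x\cdot\omega).
\]
At $y=0$ we have $\bH[\varrho+w]\to-\varrho/2$. So every Taylor coefficient of $\partial_i\bar t$ is $O(e^{-\tau/4})$, and hence is zero. Now \eqref{eq:uq} at $z=0$ gives $c\cdot\omega=\bar x\cdot\omega+r\Ptr w$ and $\phi=(1-\Ptr)w$ as formal series in $y$. Thus the Taylor coefficients of $b$ are bounded, and those of $\psi$ are $O(e^{\eps\tau})$ for every $\eps>0$. It follows that those of the term $\cR$ in \eqref{eq:U} are $O(e^{-\tau/4})$.

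If the claim for $\psi$ holds in degrees below $|\beta|$, then $\psi_\beta=D^\beta\psi(0,\cdot)$ solves
\[
\partial_\tau\psi_\beta=L_0\psi_\beta+\cB(U(0,\tau))\psi_\beta+O(e^{-\mu\tau}).
\]
By linearity, \eqref{eq:maxreg} also holds with $e^{\nu(\tau-T)}$ replaced by $e^{-\mu(\tau-T)}+\eta e^{(\tau-T)/4}$, uniformly in $\eta>0$. The corresponding norm of $\psi_\beta$ is finite. For large $T$ we can absorb the term with $\cB$, and then let $\eta\to0$.
\end{proof}

The constants in this lemma depend on $\beta$ in an unknown way. The rest of the section overcomes this.

\subsection{Holomorphic extensions}
Let $\kappa=\frac1{10}$ and
\[
\Omega_\rho=\{\zeta\in\C^k:\ |\zeta-y|<\kappa(\rho-|y|)\text{ for some }y\in\R^k\}.
\]
This is the ball of radius $\rho$ for a real norm on $\C^k$ that lies between $|\zeta|$ and $|\zeta|/\kappa$. Its real points form $B_\rho$. Domains of this shape are natural for the heat equation, cf.\ \cite{SW}. Let $\bA(\tau,\rho,\eps)$ be the statement that $\cM(\tau)$ is a neck over $B_{\rho/r}$ and that $U(\cdot,\tau)$ extends holomorphically to $\Omega_\rho$ with norm at most $\eps$. The following lemma is proved in Appendix \ref{app}.

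\begin{lemma}\label{lem:complex}
{\normalfont(a)} For every $S\ge1$ there are $\eps_S,R_S>0$ such that, if $\rho>R_Sr$, then $\bA(\tau,\rho,\eps_S)$ implies $\bA(\tau+s,\rho-R_Sr,1)$ for $1\le s\le S$. Here $r=e^{-\tau/2}$.

{\normalfont(b)} For all $R,\eps>0$, the statement $\bA(\tau,Rr,\eps)$ holds when $\tau$ is large.
\end{lemma}

For a smooth function $f$ near $0\in\R^k$ with values in a Banach space, we measure its jet by
\[
[f]_{N,\rho}=\inf\Big\{\sup_{\Omega_\rho}\|\hat f\|:\ \hat f\text{ is holomorphic on }\Omega_\rho\text{ and }\hat f-f=O(|y|^N)\Big\}.
\]
We call such $\hat f$ a lift of order $N$. This seminorm increases with $N$ and with $\rho$. By Cauchy's estimates,
\begin{equation}\label{eq:cauchy}
[D^if]_{N,\rho-d}\le C(n)\,d^{-i}[f]_{N+3,\rho}\qquad(1\le i\le3,\ 0<d<\rho).
\end{equation}

\begin{lemma}\label{lem:schwarz}
If $f$ is holomorphic on $\Omega_\rho$ with $\|f\|\le1$, and $0<s\le\frac12$, then
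\[
\sup_{\Omega_{(1-s)\rho}}\|f\|\le[f]_{N,\rho}+2\exp(-Ns^{40}).
\]
\end{lemma}

\begin{proof}
We may take $\rho=1$. Let $\hat f$ be a lift with $\|\hat f\|\le1$, and let $0\ne\zeta\in\Omega_{1-s}$. The convex domain $\{\lambda\in\C:\lambda\zeta\in\Omega_1\}$ contains the disc of radius $\kappa(1-(1-s)\lambda)$ about each $\lambda\in[0,1]$. So the hyperbolic distance from $0$ to $1$ in this domain is at most
\[
\int_0^1\frac{2\,d\lambda}{\kappa(1-(1-s)\lambda)}\le40\log\frac1s.
\]
A Riemann map that fixes $0$ therefore sends $1$ to a point of modulus at most $1-s^{40}$. The Schwarz lemma gives $\|(f-\hat f)(\zeta)\|\le2(1-s^{40})^N$.
\end{proof}

\begin{lemma}[A rough estimate]\label{lem:rough}
There is $c_*>0$ such that $\bA(\tau,c_*r^{1/100},1)$ holds for all large $\tau$. Consequently, for all large $\tau$,
\begin{equation}\label{eq:rough}
[U(\tau)]_{M,1}\le r^{-M/50}\qquad\text{for every }M\ge1.
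\end{equation}
\end{lemma}

\begin{proof}
Take $\eps_2,R_2$ from Lemma \ref{lem:complex}(a) with $S=2$. Let $s=10^{-3}$, and fix $N$ with $2\exp(-Ns^{40})\le\eps_2/2$. For large $\tau_1$ define $c_*$ so that $\rho(\tau):=c_*r^{1/100}$ equals $10^3R_2r$ at $\tau=\tau_1$. Then $\rho(\tau+1)\le(1-s)(\rho(\tau)-R_2r)$ for $\tau\ge\tau_1$. If $\tau_1$ is large, then $\bA(\tau_1,\rho(\tau_1),\eps_2)$ holds by Lemma \ref{lem:complex}(b). Also $[U(\tau)]_{N,\rho(\tau_1)}\le\eps_2/2$ for all $\tau\ge\tau_1$, by Lemma \ref{lem:jets} with the Taylor polynomial as a lift. By Lemmas \ref{lem:complex}(a) and \ref{lem:schwarz}, $\bA(\tau,\rho(\tau),\eps_2)$ then passes from $\tau$ to $\tau+1$. Lemma \ref{lem:complex}(a) covers the intermediate times.

By Cauchy's estimates, the Taylor polynomial of $U(\tau)$ of degree $M-1$ is bounded on $\Omega_1$ by $(\kappa\rho(\tau))^{-M}$. This gives \eqref{eq:rough}.
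\end{proof}

\subsection{Lengthening the jet}
The next lemma is the main step. Up to order about $2N$, the terms of order at least $N$ enter \eqref{eq:U} linearly. Each time we give up three orders, we gain a factor $r$ from $\cR$, and these gains outweigh the loss in \eqref{eq:rough}.

\begin{lemma}\label{lem:lengthen}
There are $\eps_*>0$, $C_*\ge1$ and $T_*$ with the following property. Let $N\ge100$, $T\ge T_*$, $r_T=e^{-T/2}$ and $Nr_T^{1/4}<\rho\le1$. Suppose that $\bA(T,\rho,\eps_*)$ holds, and that $[U(\tau)]_{N,\rho}\le\eps_*$ for all $\tau\ge T$. Put $N'=\lfloor3N/2\rfloor$ and $\rho'=\rho-Nr_T^{1/4}$. Then for all $\tau\ge T$,
\begin{align*}
[b(\tau)]_{N',\rho'}&\le\sup_{\Omega_\rho}|b(T)|+r_T^{1/2},\\
[\psi(\tau)]_{N',\rho'}&\le C_*\Big(\sup_{\Omega_\rho}\|\psi(T)\|+r_T^{1/2}\Big)e^{-\mu(\tau-T)}.
\end{align*}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n$. Put $s=\tau-T$ and $d=r_T^{1/4}$.

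\textbf{Step 1 (Nonlinear terms).} Let $F$ be holomorphic near zero. Let $f_0$ be a small lift of $f$ of order $J$, and let $f_1$ be any lift of order $M$, where $J\le M\le2J$. Then $F(f_0)+F'(f_0)(f_1-f_0)$ is a lift of $F(f)$ of order $M$, because terms quadratic in $f_1-f_0$ are $O(|y|^{2J})$. We choose the lifts componentwise, with norms at most twice the infimum. Apply this to $\cB(U)\psi$ with $J=N$, and to $\cR$ with $J=N-3$. Using $\cB(0)=0$, $\cR(U,0,0,0)=0$ and \eqref{eq:cauchy}, we get for $N\le M\le2N-6$ and $d<\sigma\le\rho$ that
\begin{align}
[\cB(U)\psi]_{M,\sigma}&\le C\eps_*[\psi]_{M,\sigma}+C[\psi]_{N,\sigma}[b]_{M,\sigma}\le C\eps_*[U]_{M,\sigma},\label{eq:tameB}\\
[\cR]_{M,\sigma-d}&\le Cr_T^{3/4}e^{-s/2}[U]_{M+3,\sigma}.\label{eq:tameR}
\end{align}

\textbf{Step 2 (Linear estimate).} Estimate \eqref{eq:maxreg} remains true with the seminorms $[\cdot]_{M,\sigma}$ in place of the norms, with a constant independent of $M$ and $\sigma$. To see this, choose almost optimal lifts of $\psi(T)$ and $g(\tau)$. The jet of $g$ is continuous in $\tau$, so by a partition of unity its lifts can be chosen continuous in $\tau$. Apply $\mathcal K_\nu$ at each point of $\Omega_\sigma$. The result is holomorphic and satisfies \eqref{eq:maxreg}. It is a lift of $\psi$, because by Lemma \ref{lem:jets} each Taylor coefficient of $\psi$ is $o(e^\tau)$, and so is given by $\mathcal K_\nu$.

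\textbf{Step 3 (Descent).} Let $I=\lfloor N/10\rfloor$. For $0\le i\le I$ put
\[
M_i=2N-6-3i,\qquad\sigma_i=\rho-id,\qquad\nu_i=\tfrac14+\tfrac12(I-i),\qquad Y_i=r_T^{-(I-i)/2}.
\]
We claim that
\begin{equation}\label{eq:descent}
[U(\tau)]_{M_i,\sigma_i}\le Y_ie^{\nu_is}\qquad\text{for all }\tau\ge T.
\end{equation}
For $i=0$ this follows from \eqref{eq:rough}, since $I/2\ge N/25$. Suppose that it holds for some $i<I$. By \eqref{eq:tameR},
\[
[\cR]_{M_{i+1},\sigma_{i+1}}\le Cr_T^{1/4}Y_{i+1}e^{\nu_{i+1}s}.
\]
The quantity $Y=\sup_{\tau\ge T}e^{-\nu_{i+1}s}[U]_{M_{i+1},\sigma_{i+1}}$ is finite by Lemma \ref{lem:jets}. Integrate the equation for $b$ from $T$, apply Step 2 to the equation for $\psi$, and use \eqref{eq:tameB}. This gives
\[
Y\le C\eps_*+C\eps_*Y+Cr_T^{1/4}Y_{i+1}.
\]
Since $Y_{i+1}\ge1$, we get $Y\le Y_{i+1}$ if $\eps_*$ is small and $T_*$ is large. This proves \eqref{eq:descent}.

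\textbf{Step 4 (Conclusion).} We have $M_I-3\ge N'$ and $\sigma_I-d\ge\rho'$. So \eqref{eq:tameR} and \eqref{eq:descent} with $i=I$ give $[\cR]_{N',\rho'}\le Cr_T^{3/4}e^{-s/4}$. Integration proves the estimate for $b$. In particular $[b]_{N',\rho'}\le2\eps_*$, so the first inequality in \eqref{eq:tameB} gives $[\cB(U)\psi]_{N',\rho'}\le C\eps_*[\psi]_{N',\rho'}$. Now apply Step 2 with $\nu=-\mu$. The quantity $\sup e^{\mu s}[\psi]_{N',\rho'}$ is finite by Lemma \ref{lem:jets}, so this term can be absorbed. The estimate for $\psi$ follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:analytic}}
\textbf{Step 1 (Parameters).} Fix $S\ge16$ with $C_*e^{-\mu S}\le\frac1{16}$, and fix $\eps>0$ with $3\eps\le\min\{\eps_S,\eps_*\}$. For $j\ge0$ put
\[
s_j=\frac1{10(j+1)^2},\qquad\theta_j=\frac{2^{-j}\eps}{16C_*},\qquad N_{j+1}=\lfloor3N_j/2\rfloor.
\]
Since $N_j$ grows geometrically, we can fix $N_0\ge100$ so that $2\exp(-N_js_j^{40})\le\theta_j$ for all $j$. Finally let $T_0$ be large, and put $T_j=T_0+jS$, $r_j=e^{-T_j/2}$ and
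\[
\rho_0=r_0^{1/50},\qquad\hat\rho_j=(1-s_j)(\rho_j-R_Sr_j),\qquad\rho_{j+1}=\hat\rho_j-N_jr_{j+1}^{1/4}.
\]
We have $\sum s_j<\frac15$ and $\sum N_jr_j^{1/4}\le2N_0r_0^{1/4}$. So if $T_0$ is large, then $\rho_j\ge\rho_0/2$ and $r_j^{1/2}\le\theta_j$ for all $j$.

\textbf{Step 2 (Induction).} We claim that for every $j$ the statement $\bA(T_j,\rho_j,3\eps)$ holds, and that for all $\tau\ge T_j$,
\begin{equation}\label{eq:induction}
[b(\tau)]_{N_j,\rho_j}\le(2-2^{-j})\eps,\qquad[\psi(\tau)]_{N_j,\rho_j}\le2^{-j}\eps\,e^{-\mu(\tau-T_j)}.
\end{equation}
For $j=0$ and large $T_0$, \eqref{eq:induction} follows from Lemma \ref{lem:jets}. The statement $\bA(T_0,\rho_0,3\eps)$ follows from Lemma \ref{lem:rough} and Cauchy's estimate, because $U(0,T_0)$ and $\rho_0/r_0^{1/100}$ tend to zero as $T_0\to\infty$.

Assume the claim for $j$. Lemma \ref{lem:complex}(a) gives $\bA(T_{j+1},\rho_j-R_Sr_j,1)$. By Lemma \ref{lem:schwarz} and \eqref{eq:induction},
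\begin{equation}\label{eq:sup}
|b(T_{j+1})|\le(2-2^{-j})\eps+\theta_j,\qquad\|\psi(T_{j+1})\|\le2\theta_j\qquad\text{on }\Omega_{\hat\rho_j}.
\end{equation}
In particular $\bA(T_{j+1},\hat\rho_j,3\eps)$ holds. Apply Lemma \ref{lem:lengthen} with $T_{j+1}$, $N_j$ and $\hat\rho_j$. For $\tau\ge T_{j+1}$ it gives
\[
[b(\tau)]_{N_{j+1},\rho_{j+1}}\le(2-2^{-j})\eps+2\theta_j,\qquad[\psi(\tau)]_{N_{j+1},\rho_{j+1}}\le3C_*\theta_je^{-\mu(\tau-T_{j+1})}.
\]
This implies \eqref{eq:induction} for $j+1$.

\textbf{Step 3 (The singular set).} The axes $c_j=c(\cdot,T_j)$ are holomorphic on $\Omega_{\rho_0/2}$, with $|Dc_j|\le3\eps$ and $c_j(0)\to0$. Lemma \ref{lem:persist}(a) gives $|c_{j+1}-c_j|\le Cr_j$ on $B_{\rho_0/4}$. So on this ball $c_j$ converges to a limit $c_\infty$, with $|c_j-c_\infty|\le Cr_j$. By Montel's theorem $c_\infty$ is real analytic.

Let $q=(c_\infty(y),y,0)$ with $y$ small. A subsequence of $\cM^q(T_j)$ converges to an integral varifold shrinker. By \eqref{eq:sup} and Cauchy's estimates, $\psi(T_j)$ and $r_jDb(T_j)$ tend to zero near $y$. So one component of this shrinker is a round cylinder congruent to $\cC_{n,k}$, with multiplicity one. It is itself a shrinker, hence a rotation of $\cC_{n,k}$. Any further part of the shrinker would add at least $1$ to the Gaussian density at $q$. For small $y$ this contradicts the upper semicontinuity of the density at $p_\circ$. Hence $q\in K$. By (K3), no other singularity near $p_\circ$ has the same $y$-coordinate as $q$. \qed

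\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By a rigid motion and a time translation, any point of $\cS_k(\bM)$ can be taken to be $p_\circ$. Let $K$ and $G$ be as in Proposition \ref{prop:G}.

\subsection{Smoothness}\label{ss:smooth}
Let $V$ be a linear subspace that contains $\ker dG(p_\circ)$. Choose a linear map $\pi$ on $\rW_-$ such that $\pi\circ dG(p_\circ)$ is surjective with kernel $V$. Near $p_\circ$ the set $\{\pi G=0\}$ is a $C^\infty$-submanifold that is tangent to $V$ and contains $\cS_k(\bM)$. By Corollary \ref{cor:kernel} we may take $V$ to be the span of the $\partial_{y_i}$ with $i\notin\mathcal I$. This proves (i).

\subsection{Singular times}
Let $K_l$ be the set of points of $K$ at which $dG$ has rank $l$. For $p\in K_l$ choose $\pi:\rW_-\to\R^l$ such that $\pi\circ dG(p)$ is surjective. Near $p$ the set $\Gamma=\{\pi G=0\}$ is a smooth manifold that contains $K$. At each $q\in K_l$ near $p$ we have $T_q\Gamma=\ker dG(q)$, by counting dimensions. By Corollary \ref{cor:kernel}, $q$ is then a critical point of $\ft|_\Gamma$. The critical values of a real $C^N$ function on a $d$-manifold have zero $\mathcal H^{d/N}$ measure \cite[3.4.3]{Fed}. So those of $\ft|_\Gamma$ have Hausdorff dimension zero. Countably many such pieces cover each $K_l$, and countably many sets $K$ cover $\cS_k(\bM)$. This proves (ii).

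Spherical singularities are isolated, so there are only countably many. Corollary \ref{cor:times} follows, since a connected subset of $\R$ of dimension zero is a point.

\subsection{The dichotomy}
Take $V=\{0\}\times\R^k\times\{0\}$ in Section \ref{ss:smooth}. This gives a smooth graph $\gamma(y)=(\bar x(y),y,\bar t(y))$ that contains $\cS_k(\bM)$ near $p_\circ$. If $G\circ\gamma$ vanishes to infinite order at $0$, then Proposition \ref{prop:analytic} applies.

Otherwise some component $g$ of $G\circ\gamma$ vanishes to a finite order $d$ at $0$. Choose a basis $v_1,\dots,v_k$ of $\R^k$ and a ball about $0$ on which no $\partial_{v_i}^dg$ vanishes. In this ball the zero set of $g$ is covered by the smooth hypersurfaces $\{\partial_{v_1}^lg=0,\ \partial_{v_1}^{l+1}g\ne0\}$, $0\le l<d$. By Rolle's theorem it meets each line parallel to some $v_i$ at most $d$ times. The area formula for the projections along the $v_i$ shows that it has finite $\mathcal H^{k-1}$ measure. By (K3), the parabolic distance between $p,q\in K$ is comparable to $|y_p-y_q|$. So $\cS_k(\bM)$ has finite $(k-1)$-dimensional parabolic Hausdorff measure near $p_\circ$.

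Thus one of the two local descriptions in (iii) holds at each point of $\cS_k(\bM)$. They exclude each other, and each is an open condition. This proves (iii). \qed

\subsection{Proof of Corollary \ref{cor:white}}
We use the mean convex neighborhood and canonical neighborhood theorems, in the following form.

\begin{theorem}[\cite{CHH,CHHW}; see also {\cite[Theorems 1.11 and 1.12]{BL2}}]\label{thm:canonical}
Let $\bM$ be as in Corollary \ref{cor:white} and let $p\in\cS_1(\bM)$. Near $p$ the support of $\bM$ is the graph $t=\bu(X)$ of a $C^1$ function, whose critical points correspond to the singularities. Along any sequence of regular points converging to $p$, the flows rescaled by the mean curvature subconverge smoothly, either to a round shrinking $S^{n-1}\times\R$ or to a strictly convex flow (a sphere, a bowl or an ancient oval).
\end{theorem}

The singular set is compact, and spherical singularities are isolated. By Theorem \ref{thm:main}(iii), it remains to show that a point $p_\circ$ that is isolated in $\cS_1(\bM)$ is not a limit of spherical singularities.

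For small $s\ne0$ consider $\bu$ on the disc $\Delta_s=\{|x|\le|s|,\ y=s\}$. The tangent flow at $p_\circ$ shows that $\bu$ has negative outer normal derivative on $\partial\Delta_s$. We claim that, for small $s$, every critical point of $\bu|_{\Delta_s}$ is a strict local maximum. This is clear at a singular point, which must be spherical. At a regular critical point the normal of the flow is $\pm\partial_y$, and the Hessian of $\bu|_{\Delta_s}$ is negative definite if the time slice is strictly convex there. So if the claim fails for $s_i\to0$, the limit in Theorem \ref{thm:canonical} is a shrinking cylinder with axis orthogonal to $\partial_y$. There are then spacetime points $q_i\to p_\circ$ such that $\cM^{q_i}$ is close to $\cC_{n,1}$ at a fixed large time, and close to a cylinder with orthogonal axis at a later time. This contradicts Theorem \ref{thm:stability}.

By the mountain pass theorem, $\bu|_{\Delta_s}$ therefore has a single critical point $x(s)$, which is its maximum point. It depends continuously on $s$, and $F(s)=\bu(x(s),s)$ is $C^1$ with $F'(s)=\partial_y\bu(x(s),s)$. By (K3), each spherical singularity near $p_\circ$ lies over a point $(x(s),s)$ with $s\ne0$, and it gives a strict local maximum of $F$. If there were two on the same side of $0$, then $F$ would have a local minimum between them. This would give a critical point of $\bu$ that is not a strict local maximum, and hence another point of $\cS_1(\bM)$. That is a contradiction. \qed

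\appendix
\section{Short time behavior of necks}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:persist}]
Comparison with spheres of radius $2\sqrt n$ shows that the shell $\{4\sqrt n\le|x-c(y)|\le7\sqrt n\}$ over $B_{R-2\sqrt n}$ stays empty until $t=0$. So the part of $\bM$ inside the shell is a unit-regular Brakke flow over that ball. Suppose that (a) fails along a sequence with $\eps\to0$ and $R_0\to\infty$. Center each flow at the point of the axis where it fails. The inner parts at $t=-1$ converge to $\cC_{n,k}$ in $C^{2,\alpha}_{\rm loc}$. By pseudolocality \cite[Theorem 1.5]{INS}, local regularity \cite{W05} and unit regularity, they are smooth with uniform estimates for a definite time. The limit is a smooth flow with bounded curvature, so it is the shrinking cylinder. Repeating this finitely many times, we reach $t=-e^{-S}$. Schauder estimates up to the initial time give convergence in the parabolic $C^{2,\alpha}$ norm. This contradiction proves (a).

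For (b), normalize the initial time to $t=-1$ and take $\eta$ small. By (a), $h-\varrho\sqrt{-t}$ solves a linear uniformly parabolic equation with bounded H\"older coefficients. For $|y_0|\le R/2+1$, compare it on $B_{R/3}(y_0)$ with
\[
e^{C(t+1)}\Big(\|u(\tau)\|_{C^0(B_R)}+Ce^{-R/(4k)}\sum_i\cosh(y-y_0)_i\Big).
\]
This gives the $C^0$ estimate, and interior estimates give the others.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:complex}]
We use a local form of Angenent's parameter trick \cite{Ang}.

(a) Rescale so that the initial time is $t=-1$, and let $R=\rho/r$. Let $c$ be the initial axis and $b=Dc$. By Cauchy's estimates, $\bM(-1)$ is a $C\eps_S$-neck over $B_{R-1}$. Let $R'=R-R_0-3$. By Lemma \ref{lem:persist}(a), $v=h-c\cdot\omega-\varrho\sqrt{-t}$ is as small as we wish in $C^{2,\alpha}$ over $B_{R'+2}\times[-1,-e^{-S}]$. By \eqref{eq:mcf},
\[
\partial_tv=F(\omega,t,J^2v,J^1b),
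\]
where $J$ denotes spatial jets. The function $F$ is holomorphic in the jets near zero and vanishes at zero. Its linearization in $v$ is $\Delta_y+(\Delta_\omega+m)/(2m|t|)$. Multiply $v$ and $b$ by a cutoff that is $1$ on $B_{R'+1}$ and is supported in $B_{R'+2}$. The resulting functions satisfy $\partial_t\tilde v=F(\omega,t,J^2\tilde v,J^1\tilde b)+g$ on $S^m\times\R^k$, where $g$ is small in $C^\alpha$ and vanishes over $B_{R'}$.

Mollify $\kappa(R'-1-|y|)_+$ at unit scale to get $\varphi\ge0$ with
\[
\kappa(R'-2-|y|)\le\varphi\le\kappa(R'-|y|)_+,\qquad|D\varphi|\le\kappa,\qquad\|D\varphi\|_{C^3}\le C.
\]
For $\zeta\in\C^k$ with $|\zeta|<1$ put $\Theta_\zeta(y)=y+\varphi(y)\zeta$. This map sends $B_{R'}$ into $\Omega_{R'}$ and is the identity elsewhere. For real $\zeta$ it is a diffeomorphism, $g\circ\Theta_\zeta=g$, and $\tilde v\circ\Theta_\zeta$ solves the equation obtained by replacing $D$ by $(D\Theta_\zeta)^{-\top}D$ and $J^1\tilde b$ by $(J^1\tilde b)\circ\Theta_\zeta$. By hypothesis, this equation and its initial value extend holomorphically to complex $\zeta$, and the data stay small.

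The linearized operator has the coefficient matrix $(D\Theta_\zeta)^{-1}(D\Theta_\zeta)^{-\top}$ in the $y$ variables, and this is within $\frac14$ of the identity. So the real and imaginary parts form a strongly parabolic system. Its Cauchy problem is uniquely solvable in $C^{2,\alpha}$, with bounds independent of $\zeta$ and $R$ \cite[Chapter VII]{LSU}. The contraction principle gives a unique small solution $v_\zeta$ of the nonlinear problem, which is holomorphic in $\zeta$. For real $\zeta$ it equals $\tilde v\circ\Theta_\zeta$, by uniqueness.

Hence, for each real $y$, the function $v(t)$ extends holomorphically to the complex ball of radius $\varphi(y)$ about $y$, with small values in $C^{2,\alpha}(S^m)$. If two of these balls meet, their intersection is convex and contains a real open set, so the extensions agree. Thus $v(t)$ extends to $\Omega_{R'-2}$. The axis at time $t$ is given by $c\cdot\omega+\Ptr v$, and $\phi=|t|^{-1/2}(1-\Ptr)v$. So $U$ is holomorphic and small on $\Omega_{R'-3}$. This proves (a), with $R_S=R_0+6$.

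(b) Rescale so that the time $\tau-1$ becomes $t=-1$. Take $R'=R+3$, $c=0$ and $b=0$. For large $\tau$, the function $v=h-\varrho\sqrt{-t}$ is as small as we wish over $B_{R'+2}\times[-1,-e^{-1}]$. Repeat the argument with $\Theta_\zeta(y,t)=y+\vartheta(t)\varphi(y)\zeta$, where $\vartheta$ increases linearly from $0$ to $1$. The initial value no longer depends on $\zeta$. The equation gains a linear first order term whose coefficients are bounded in terms of $R$, which changes only the Schauder constant.
\end{proof}

\end{document}
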